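\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\kS}{\mathfrak{S}}
\DeclareMathOperator{\Id}{Id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Sliding Jucys--Murphy products and symmetric group characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We slide a product of Jucys--Murphy elements along $\{1,\ldots,n\}$. Its renormalized trace is a bounded polynomial function of the position, and the leading coefficient is a prescribed character value.

Taking finite differences gives a two-page proof of Teyssier's uniform character bound for symmetric groups, and hence of the conjecture of Moore and Russell.

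The same argument removes the diagonal length from that bound: we obtain $|\chi^\lambda(\sigma)|\leq (6s/n)^{|\sigma|}$ for every diagram $\lambda$ with $n$ boxes and maximal hook length $s$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}

For a Young diagram $\lambda\vdash n$, write $\lambda_1$ and $\lambda_1'$ for the lengths of its first row and first column, $s=\lambda_1+\lambda_1'-1$ for its maximal hook length, and $\delta$ for the number of boxes on its main diagonal. The corresponding irreducible representation of $\kS_n$ has dimension $d_\lambda$, and $\chi^\lambda$ denotes its character divided by $d_\lambda$. For $\sigma\in\kS_n$, the length $|\sigma|$ is $n$ minus the number of cycles of $\sigma$.

Teyssier \cite[Theorem 1.1]{Tey26} recently proved that $|\chi^\lambda(\sigma)|\leq(5\delta s^2/n^2)^{|\sigma|}$. We give a short proof of the following stronger statement.

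\begin{theorem}\label{thm: main}
For all $n\geq1$, $\lambda\vdash n$ and $\sigma\in\kS_n$,
\begin{equation}\label{eq: main}
|\chi^\lambda(\sigma)|\leq\left(\frac92\,\frac{\delta s^2}{n^2}\right)^{|\sigma|}
\qquad\text{and}\qquad
|\chi^\lambda(\sigma)|\leq\left(\frac{6s}{n}\right)^{|\sigma|}.
\end{equation}
\end{theorem}

The second inequality is the better one as soon as $\delta s>4n/3$, and the difference can be large. For a $t\times t$ square whose first row has been extended to length $\lfloor t^{3/2}\rfloor$, the ratio $\delta s^2/n^2$ tends to $1$, whereas $s/n$ has order $n^{-1/4}$.

A diagram is called $C$-balanced when $s\leq C\sqrt n$. For such diagrams we recover the conjecture of Moore and Russell \cite[Conjecture 3]{RS08}, first proved in \cite[Theorem 1.2]{Tey26} with the constant $5C^2$.

\begin{theorem}\label{thm: balanced}
If $\lambda\vdash n$ is $C$-balanced, then for all $\sigma\in\kS_n$,
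\begin{equation}
|\chi^\lambda(\sigma)|\leq\left(\frac{\min\left(\frac92C^2,\,6C\right)}{\sqrt n}\right)^{|\sigma|}.
\end{equation}
\end{theorem}

\subsection{Link with earlier work}

For balanced diagrams, the order $n^{-|\sigma|/2}$ was obtained by Biane \cite{Bia98} when $\sigma$ is fixed, and by Rattan and \'Sniady \cite{RS08} when $|\sigma|=O(\sqrt n)$. For arbitrary diagrams, F\'eray and \'Sniady \cite{FS11} proved that
\begin{equation}\label{eq: FS}
|\chi^\lambda(\sigma)|\leq\left(O(1)\max\left(\frac sn,\frac{|\sigma|}n\right)\right)^{|\sigma|}.
\end{equation}
Teyssier first treated balanced diagrams with $|\sigma|$ of order $n$ in \cite{Tey25}, and then all permutations in \cite{Tey26}. The latter paper shows that the term $|\sigma|/n$ in \eqref{eq: FS} is unnecessary when $\delta s=O(n)$. By Theorem~\ref{thm: main}, it is unnecessary for every shape.

\medskip

The proof in \cite{Tey26} applies the Murnaghan--Nakayama rule with the non-trivial ribbons placed between two banks of single boxes. To count the resulting tableaux, it combines bounds on addable and removable ribbons, a correlation inequality of Chan and Pak \cite{CP23} for skew dimensions, a hook identity of Stanley \cite{Sta03}, and the Cauchy--Schwarz inequality. We use none of these. Apart from elementary inequalities, our only input is that the Jucys--Murphy elements have contents as eigenvalues. On the other hand, we do not bound the number of ribbon tableaux, and for long cycles the finer estimate \cite[Theorem 5.1]{Tey26} has a better numerical constant than ours.

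\medskip

Several ideas below have precedents. Working with a block of consecutive entries in the interior of a tableau is reminiscent of the river of \cite{Tey26}. Traces of powers of a Jucys--Murphy element are the basis of Biane's approach \cite{Bia98}. It is well known that the class expansions of symmetric functions in these elements depend polynomially on $n$, see \cite{MN13,Fer12}, and our grouping of terms by the set of points they use is in the spirit of the partial permutations of Ivanov and Kerov \cite{IK99}. Finally, estimating a coefficient of a polynomial from a crude bound on its values is the \emph{polynomial method}, familiar from complexity theory \cite{MP69,NS94} and from strong convergence \cite{CGTH24}. Our contribution is to apply it with the position of the block as the variable.

\section{Sliding Jucys--Murphy products}
\subsection{Jucys--Murphy elements and contents}

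The box $u$ in row $i$ and column $j$ has content $c(u)=j-i$. The contents occurring in $\lambda$ are the $s$ integers from $1-\lambda_1'$ to $\lambda_1-1$, and their midpoint is
\[
\gamma=\frac{\lambda_1-\lambda_1'}{2}.
\]
A diagonal of $\lambda$ with $t$ boxes forces $(t,t)\in\lambda$, so each content occurs at most $\delta$ times. In particular $n\leq\delta s$.

The Jucys--Murphy elements of the group algebra $\mathbb C[\kS_n]$ are
\[
X_i=(1\ \,i)+(2\ \,i)+\cdots+(i-1\ \,i),\qquad 1\leq i\leq n,
\]
with $X_1=0$. We use the following classical fact \cite{Juc74,Mur81,OV96}. The representation $\lambda$ has a basis $(v_T)$, indexed by the standard tableaux of shape $\lambda$, such that $X_iv_T=c_T(i)v_T$, where $c_T(i)$ is the content of the box of $T$ containing $i$. Extending $\chi^\lambda$ linearly to $\mathbb C[\kS_n]$, we therefore have, for every polynomial $f$,
\begin{equation}\label{eq: JM}
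\chi^\lambda\big(f(X_1,\ldots,X_n)\big)=\frac1{d_\lambda}\sum_T f\big(c_T(1),\ldots,c_T(n)\big).
\end{equation}

\subsection{The character as a leading coefficient}\label{s: sliding}

From now on, fix $\lambda\vdash n$ and $\sigma\neq\Id$. Let $r_1,\ldots,r_m\geq2$ be the lengths of the non-trivial cycles of $\sigma$, and set
\[
\ell=|\sigma|=\sum_{j=1}^m(r_j-1)\qquad\text{and}\qquad N=n-m.
\]
Since $1\leq m\leq\ell$ and $\ell+m\leq n$, we have $N\geq\ell\geq1$ and $N\geq n/2$. For each integer $0\leq q\leq N$, define the \textbf{sliding product} at position $q$ and its renormalized trace by
\begin{equation}\label{eq: def Phi}
\Pi_q=\prod_{j=1}^m(X_{q+j}-\gamma)^{r_j-1}\qquad\text{and}\qquad\Phi(q)=\chi^\lambda(\Pi_q).
\end{equation}

The expansion of $\Pi_q$ contains conjugates of $\sigma$, together with many other terms. We never estimate those other terms: as functions of $q$ they have lower degree, so finite differences remove them exactly.

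\begin{proposition}\label{prop: polynomial}
On $\{0,1,\ldots,N\}$, the function $\Phi$ agrees with a polynomial of degree at most $\ell$ whose coefficient of $q^\ell$ is $\chi^\lambda(\sigma)$.
\end{proposition}

\begin{proof}
Conjugate $\Pi_q$ by a permutation that fixes $1,\ldots,q$ and sends $q+j$ to $y_j:=N+j$ for $1\leq j\leq m$. This gives
\begin{equation}\label{eq: relabelled}
\Phi(q)=\chi^\lambda\Bigg(\prod_{j=1}^m\Big(Y_j+\sum_{x=1}^q(x\ \,y_j)\Big)^{r_j-1}\Bigg),
\qquad\text{where } Y_j=-\gamma+\sum_{i<j}(y_i\ \,y_j).
\end{equation}
The elements $Y_j$ do not depend on $q$, and they commute with the subgroup $\kS_N$ permuting $\{1,\ldots,N\}$.

Expand the product in \eqref{eq: relabelled} for $q=N$, choosing in each of the $\ell$ factors either $Y_j$ or one transposition $(x\ \,y_j)$. For $I\subseteq\{1,\ldots,N\}$, let $A_I$ be the sum of the terms for which the set of chosen points $x$ is exactly $I$. For general $q$, the product in \eqref{eq: relabelled} is the sum of the $A_I$ over $I\subseteq\{1,\ldots,q\}$. We have $A_I=0$ if $|I|>\ell$. Moreover $gA_Ig^{-1}=A_{g(I)}$ for $g\in\kS_N$, so $\chi^\lambda(A_I)$ depends only on $|I|$. Calling this number $a_{|I|}$, we get
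\begin{equation}
\Phi(q)=\sum_{i=0}^{\ell}a_i\binom qi\qquad\text{for }0\leq q\leq N.
\end{equation}

If $|I|=\ell$, then $A_I$ consists of the $\ell!$ terms that use each point of $I$ once and use no $Y_j$. A product $(x_1\ \,y)\cdots(x_{r-1}\ \,y)$ with $x_1,\ldots,x_{r-1},y$ distinct is an $r$-cycle. Each of these terms is thus a product of disjoint cycles of lengths $r_1,\ldots,r_m$, so it is conjugate to $\sigma$. Hence $a_\ell=\ell!\,\chi^\lambda(\sigma)$.
\end{proof}

For example, take $\lambda=[2,2]$ and $\sigma=(1\ 2)(3\ 4)$. The two standard tableaux have content sequences $(0,1,-1,0)$ and $(0,-1,1,0)$, so $\Phi$ takes the values $0,-1,0$ at $q=0,1,2$. Thus $\Phi(q)=q^2-2q$, in agreement with $\chi^\lambda(\sigma)=1$.

\section{Two elementary estimates}
\subsection{Leading coefficients of bounded polynomials}

The first estimate is a rough discrete form of Chebyshev's bound on leading coefficients.

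\begin{lemma}\label{lem: leading}
Let $N\geq\ell\geq1$ be integers, let $P$ be a polynomial of degree at most $\ell$, and let $\alpha$ be its coefficient of degree $\ell$. Then
\begin{equation}
|\alpha|\leq\left(\frac6N\right)^{\ell}\max_{q\in\{0,\ldots,N\}}|P(q)|.
\end{equation}
\end{lemma}

\begin{proof}
Write $\Delta_hP(q)=P(q+h)-P(q)$. If $h_1,\ldots,h_\ell$ are positive integers with sum $N$, then
\[
\alpha\,\ell!\,h_1\cdots h_\ell=\Delta_{h_1}\cdots\Delta_{h_\ell}P(0),
\]
and the right-hand side is a signed sum of $2^\ell$ values of $P$ on $\{0,\ldots,N\}$. Since $\ell!\geq(\ell/e)^\ell$, it suffices to find such $h_i$ with geometric mean at least $eN/(3\ell)$.

We take them as equal as possible. Let $h=\lfloor N/\ell\rfloor$ and write $N/\ell=h(1+v)$. Give $N-\ell h=\ell hv$ of the $h_i$ the value $h+1$, and the others the value $h$. Using $(1+1/h)^h\geq2$, then $e^x\geq ex$ with $x=(1+v)\ln2$, and finally $\ln2>2/3$, their geometric mean is
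\[
h\Big(1+\frac1h\Big)^{hv}\geq\frac h2\,2^{1+v}\geq\frac{e\ln 2}{2}\,h(1+v)\geq\frac{eN}{3\ell}.\qedhere
\]
\end{proof}

\subsection{Size of the sliding products}

All contents lie within $s/2$ of $\gamma$, so \eqref{eq: JM} gives $|\Phi(q)|\leq(s/2)^\ell$ at once. This is enough for the second bound in \eqref{eq: main}. For the numerical constant in the first bound, we also use that the entries $q+1,\ldots,q+m$ occupy distinct boxes.

\begin{lemma}\label{lem: size}
For every integer $0\leq q\leq N$,
\begin{equation}
|\Phi(q)|^{1/\ell}\leq\frac s2-\frac{m^2}{4\delta\ell}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a standard tableau $T$ of shape $\lambda$, and set $w_j=s-2|c_T(q+j)-\gamma|$ for $1\leq j\leq m$. Each $w_j$ is a positive odd integer. The number $m_i$ of indices $j$ with $w_j=2i-1$ is at most $2\delta$, since at most two contents give this value. Therefore
\[
m^2=\sum_i m_i\Big(m_i+2\sum_{i'<i}m_{i'}\Big)\leq2\delta\sum_i(2i-1)m_i=2\delta\sum_{j=1}^m w_j.
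\]
By the inequality of arithmetic and geometric means, and since $r_j-1\geq1$,
\[
\Bigg(\prod_{j=1}^m|c_T(q+j)-\gamma|^{r_j-1}\Bigg)^{1/\ell}\leq\frac1\ell\sum_{j=1}^m(r_j-1)\frac{s-w_j}2\leq\frac s2-\frac{m^2}{4\delta\ell}.
\]
By \eqref{eq: JM}, $\Phi(q)$ is the average over $T$ of $\prod_j(c_T(q+j)-\gamma)^{r_j-1}$, and the lemma follows.
\end{proof}

\section{Character bounds}

Both inequalities of Theorem~\ref{thm: main} come from a single bound, which keeps track of the number of non-trivial cycles.

\begin{theorem}\label{thm: with m}
Let $\lambda\vdash n$, and let $\sigma\in\kS_n$ have $m\geq1$ non-trivial cycles. Then
\begin{equation}\label{eq: with m}
|\chi^\lambda(\sigma)|^{1/|\sigma|}\leq\frac{3}{n-m}\left(s-\frac{m^2}{2\delta|\sigma|}\right).
\end{equation}
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem: leading} to the polynomial of Proposition~\ref{prop: polynomial}, and bound its values with Lemma~\ref{lem: size}.
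\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
For $\sigma=\Id$ there is nothing to prove, so we keep the notation of Section~\ref{s: sliding}. As $N\geq n/2$, the right-hand side of \eqref{eq: with m} is at most $6s/n$. This is the second bound.

For the first, set $z=m/N$, so that $1/N=(1+z)/n$. Using successively $\ell\leq N$, $(z-\delta s/n)^2\geq0$ and $n\leq\delta s$, we find
\[
\frac3N\left(s-\frac{m^2}{2\delta\ell}\right)\leq3\left(\frac sn+\frac{sz}n-\frac{z^2}{2\delta}\right)\leq3\left(\frac sn+\frac{\delta s^2}{2n^2}\right)\leq\frac92\,\frac{\delta s^2}{n^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: balanced}]
Substitute $s\leq C\sqrt n$ and $\delta\leq\sqrt n$ in \eqref{eq: main}.
\end{proof}

\end{document}
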